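\documentclass[oneside,reqno,10pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Prop}{Prop}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\MC}{MC}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
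\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[Proper modules and compact Fukaya categories of Weinstein manifolds]{Proper modules over wrapped Fukaya categories and compact Fukaya categories of Weinstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study proper modules over the wrapped Fukaya category of an arbitrary Weinstein manifold of dimension at least four. First, we prove that each of them is a direct summand of a compact immersed exact Lagrangian with a bounding cochain. Hence the category of proper modules is the idempotent completion of the immersed compact Fukaya category. We then show that the completion can be omitted for plumbings of dimension at least six with any grading, and that it cannot be omitted in general. These results extend a theorem of Jeong, Karabas and Lee on non-positively graded plumbings.
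\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper compares two categories attached to a Weinstein manifold $X$. One is the {\em immersed compact Fukaya category} $\cF(X)$, whose objects are compact exact immersed Lagrangians with bounding cochains. The other is the category $\Prop\cW(X)$ of {\em proper modules} over the wrapped Fukaya category. They are related by the Yoneda functor
\[\cY\colon \cF(X)\longrightarrow \Prop\cW(X).\]
Our goal is to determine how far $\cY$ is from being an equivalence. We show that it is always an equivalence up to direct summands (Theorem \ref{thm intro main}), that summands are not needed for plumbings (Theorem \ref{thm intro plumbing}), and that they are needed in general (Theorem \ref{thm intro example}).

The closest earlier result is due to Jeong, Karabas and Lee \cite{JKL1}. They prove that $\cY$ is an equivalence when $X$ is a plumbing of cotangent bundles of dimension $2n\geq 6$ with a non-positive grading. This builds on work of Nadler--Zaslow \cite{NZ,Nad09} on cotangent bundles and of Abouzaid--Smith \cite{AS12} on plumbings. The method of \cite{JKL1} is to break a module into pieces concentrated in single degrees, and to place each piece on a union of Lagrangian cores. The first step needs non-positivity, and the second needs a skeleton that is a union of closed Lagrangians.

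For a general Weinstein manifold, the known results go from Lagrangians to modules. The functor $\cY$ is fully faithful by the generation theorems of \cite{CDGG,GPS2,JKL2}. Chantraine, Dimitroglou Rizell and Ghiggini \cite{CDG} describe the module of a closed embedded Lagrangian as a representation of the Chekanov--Eliashberg algebra of the attaching link. Our first main result goes from modules to Lagrangians.

\begin{thm}[Theorem \ref{thm main} and Corollary \ref{cor equivalence}]\label{thm intro main}
Let $X$ be a Weinstein manifold of finite type and of dimension $2n\geq4$, with any grading structure and background class. Let $E$ be a proper module over $\cW(X)$, with coefficients in any field. Then there are a finite union $L$ of immersed exact Lagrangian spheres and a bounding cochain $b$ such that $\cY(L,b)\simeq E\oplus E[1]$. In particular, $\cY$ induces an equivalence
\[\Perf\cF(X)\simeq\Prop\cW(X).\]
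\end{thm}

For plumbings we obtain more. The next theorem removes the non-positivity hypothesis from \cite[Theorem 4.5]{JKL1}.

\begin{thm}[Theorem \ref{thm plumbing}]\label{thm intro plumbing}
Let $P$ be a plumbing of dimension $2n\geq6$, graded by arbitrary integers $d_e$. Every proper module over $\cW(P;d_e)$ is the Yoneda module of a union of push-offs of the cores, equipped with local systems and a bounding cochain. In particular, $\cF(P;d_e)\simeq\Prop\cW(P;d_e)$.
\end{thm}

One might expect the same equivalence for every Weinstein manifold. This is false, so the idempotent completion in Theorem \ref{thm intro main} is necessary.

\begin{thm}[Theorem \ref{thm example}]\label{thm intro example}
For every field and every sufficiently large $n$, there are a Weinstein manifold $X$ of dimension $2n$ and a proper module over $\cW(X)$ that is not quasi-isomorphic to any twisted complex of objects of $\cF(X)$.
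\end{thm}

\begin{rmk}\mbox{}
\begin{enumerate}
\item We work with the same category $\cF(X)$ as \cite{JKL1}, and we quote the foundations of immersed Floer theory. The properties that we use are listed in Section \ref{subsec immersed}.
\item We do not determine the lowest dimension in which summands are needed. In particular, Theorem \ref{thm intro main} covers four-dimensional plumbings, but we do not know whether the completion can be omitted for them.
\end{enumerate}
\end{rmk}

Let us explain the idea behind Theorem \ref{thm intro main}. We choose a Lefschetz fibration on $X$ and write $E$ as a twisted complex of thimbles. We close up each thimble to an immersed sphere by joining it to a second copy of itself through a cylinder of large area. These areas define a filtration of Floer theory. We then construct a bounding cochain and a retraction onto $E$ together, one filtration level at a time. Because $E$ is a module over the {\em fully} wrapped category, all the obstruction groups vanish. No disc passing through the cylinders has to be counted.

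Several ingredients are borrowed. The spheres are relatives of matching spheres \cite{Sei} and of Guillermou's doubling construction \cite{Gui}. The filtration comes from the integrated maximum principle of Abouzaid--Seidel \cite{AS10}; compare \cite[Proposition 1.37]{GPS2}. The induction is the obstruction theory of \cite{FOOO}. For Legendrian links in dimension three, Pan and Rutherford \cite{PR} proved a related realization theorem for augmentations by immersed fillings. Theorem \ref{thm intro example} combines Thom's discovery that some homology classes are not represented by manifolds \cite{Thom} with Sunada's use of non-isomorphic $G$-sets having the same permutation representation \cite{Sun}.

Section \ref{sec prelim} collects preliminaries. Theorems \ref{thm intro main} and \ref{thm intro plumbing} are proved in Sections \ref{sec main} and \ref{sec plumbing}. Section \ref{sec applications} gives applications and the example of Theorem \ref{thm intro example}.

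\section{Preliminaries}\label{sec prelim}

\subsection{Modules and a lifting lemma}

We fix a field $k$ and follow the conventions of \cite{Sei}. Modules are right $A_\infty$-modules. A module is {\em proper} if its values have finite-dimensional total cohomology. We write $\Tw$ for twisted complexes and $\Perf$ for their idempotent completion. Restriction of modules to a generating subcategory is an equivalence, and pull-back of modules along a localization is fully faithful.

Let $\fg$ be a curved $A_\infty$-algebra and $\fn$ a right $\fg$-module. Suppose that $\fg=\prod_w\fg_w$ and $\fn=\prod_w\fn_w$, where the {\em weight} $w$ runs over a closed discrete subset of $[0,\infty)$. Suppose also that the operations $\mu^d$ are continuous and never decrease the total weight. Write $\bar\mu^d$ for their weight-preserving parts. To ensure convergence, assume either that $\fg_0=0$ or that $\mu^d=0$ for large $d$. For $b\in\fg^1$ and $\phi\in\fn^0$, consider the equations
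\begin{equation}\label{eqn MC}
\sum_{d\geq0}\mu^d(b,\dots,b)=0,\qquad \sum_{d\geq0}\mu^{d+1}(\phi,b,\dots,b)=0.
\end{equation}

Let $(\delta,\phi_0)\in\fg_0^1\oplus\fn_0^0$ solve \eqref{eqn MC} with $\bar\mu$ in place of $\mu$. Inserting $\delta$ in all possible ways defines differentials on $\fg_w$ and $\fn_w$. Up to sign, it also defines chain maps
\[\Psi_w\colon\fg_w\to\fn_w,\qquad \Psi_w(x)=\sum\bar\mu(\phi_0,\delta,\dots,\delta,x,\delta,\dots,\delta).\]

\begin{lem}\label{lem lifting}
If $\Psi_w$ is a quasi-isomorphism for every $w>0$, then \eqref{eqn MC} has a solution $(b,\phi)$ whose weight zero part is $(\delta,\phi_0)$.
\end{lem}

\begin{proof}
Let $\fq=\fg\oplus\fn[-1]$ be the square-zero extension, in which an operation involving $\fn$ vanishes unless the only entry from $\fn$ is the leftmost one. Then \eqref{eqn MC} is the equation $\MC(y):=\sum\mu^d(y,\dots,y)=0$ for $y=(b,\phi)\in\fq^1$. Let $\partial$ be the weight-preserving differential on $\fq$ twisted by $y_0=(\delta,\phi_0)$. The complex $(\fq_w,\partial)$ is a shift of the cone of $\Psi_w$, so it is acyclic for $w>0$.

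Suppose that $y$ has weight zero part $y_0$ and that $\MC(y)$ has weight at least $w>0$. This holds initially for $y=y_0$. Let $o$ be the weight $w$ part of $\MC(y)$. The $A_\infty$-relations give $\sum\mu(y,\dots,y,\MC(y),y,\dots,y)=0$, and the weight $w$ part of this identity is $\partial o=0$. Thus $o=\partial\eta$ for some $\eta\in\fq_w^1$. Then $\MC(y-\eta)$ has weight greater than $w$. Repeating this step gives a solution, since the weights are discrete.
\end{proof}

\subsection{The immersed compact Fukaya category}\label{subsec immersed}

Let $(X,\theta)$ be a Weinstein manifold of finite type and of dimension $2n\geq4$, with a grading structure and a background class. A {\em brane} is an exact Lagrangian immersion $L$ that is embedded and cylindrical outside a compact set and has only transverse double points. It carries a potential $f$ with $df=\theta|_L$, a grading, a relative spin structure and a local system of finite rank.

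A {\em generator} is a double point with an ordering of its branches, called the source and the target. Its {\em action} is
\[a(x)=f(\text{target})-f(\text{source}),\]
which we require to be nonzero. The generators of $CF(A,B)$ have source on $A$ and target on $B$.

We use the following properties from \cite{EES,CDGG,Gao,GPS1,GPS2,JKL2}.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} The generators of positive action span a finite-dimensional curved $A_\infty$-algebra $\fg(L)$, dual to the Chekanov--Eliashberg algebra of the Legendrian lift of $L$. Its operations count rigid $J$-holomorphic discs $u$ with an output corner $x_0$ and input corners $x_1,\dots,x_d$. These satisfy
\[0<\int u^*d\theta=a(x_0)-\sum_{i\geq1}a(x_i).\]
Let $X_0$ be a Liouville domain for $X$ whose interior contains all double points. Then $J$ can be taken generic inside $X_0$ and of contact type outside it.

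\item\label{F2} Consider an ordered finite collection of branes in general position, with disjoint ends. After adding rapidly increasing constants to the potentials, the generators of $CF(A,B)$ have positive action whenever $A$ precedes $B$. The Floer operations among these complexes are then among the operations of \ref{F1} for the union. For embedded branes, this defines a directed category $\cO$. It has functors to the partially wrapped categories $\cW(X,\ff)$, for stops $\ff$ disjoint from the ends, and these are compatible with removing stops.
\end{enumerate}

\begin{dfn}[{\cite[Definition 4.3]{JKL1}}]
The objects of the {\em immersed compact Fukaya category} $\cF(X)$ are pairs $(L,b)$, where $L$ is a compact brane and $b\in\fg(L)^1$ satisfies $\sum_d\mu^d(b,\dots,b)=0$. We call $b$ a {\em bounding cochain}.
\end{dfn}

\begin{enumerate}[label=(F\arabic*),start=3]
\item\label{F3} Each $(L,b)\in\cF(X)$ has a proper Yoneda module $\cY(L,b)$ over $\cW(X)$. Since $L$ is compact, no wrapping is needed to compute it. Its restriction to a directed category $\cO$ as in \ref{F2} is $CF(-,L)$, with $b$ inserted along $L$.

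\item\label{F4} Each $(L,b)$ is generated by cocores \cite[Theorem 6.1]{JKL2}. Hence $\cY$ is fully faithful.
\end{enumerate}

\begin{lem}\label{lem cones}
The category $\cF(X)$ is closed under shifts and cones.
\end{lem}

\begin{proof}
Shifts change the grading. Let $x$ be a closed morphism of degree zero from $(L_0,b_0)$ to $(L_1,b_1)$. After a Hamiltonian isotopy, $L_0$ and $L_1$ are in general position. Add a large constant to the potential of $L_1$, so that all generators of $CF(L_0,L_1)$ have positive action. Then $b_0+b_1+x$ is a bounding cochain on $L_0[1]\cup L_1$, and this object is the cone of $x$.
\end{proof}

\subsection{Lefschetz fibrations}\label{subsec lefschetz}

By \cite[Theorem 1.10]{GP}, $X$ is deformation equivalent to the total space of a Lefschetz fibration with Weinstein fibre $(F,\lambda)$. A deformation is induced by an exact symplectomorphism \cite[Proposition 11.8]{CE}, which changes neither $\cW(X)$ nor the actions of double points. So we may assume that $X$ is such a total space. Then $\partial_\infty X$ is an open book with page $F$. Fix a distinguished basis of thimbles $T_1,\dots,T_m$. These are pairwise disjoint cylindrical Lagrangian planes, whose boundaries are Legendrian lifts of the vanishing cycles in successive pages.

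A slab of pages has the form $(F\times I,\lambda+dt)$. If $Z_F$ is the Liouville field of $F$, the contact vector field $-Z_F-t\partial_t$ contracts the slab into itself. Hence, for any $\ell$, we may arrange the following.
\begin{itemize}
\item A contact form $\alpha$ on $\partial_\infty X$ equals $\lambda+dt$ on a slab $F\times[-\ell,\ell]$.
\item Each $\partial T_i$ is a translate, in the $t$-direction, of a Legendrian sphere $\Lambda_i\subset F\times(-\frac14,\frac14)$ whose projection to $F$ is an embedding.
\end{itemize}
We call $t$ the {\em height}. For an integer $t$, let $T_i^t$ be obtained from $T_i$ by dragging its end, within the slab, to the translate of $\Lambda_i$ by $t$. For an integer $s$, let $\ff_s$ be the core of $F\times\{s\}$.

\begin{lem}\label{lem lefschetz}\mbox{}
\begin{enumerate}
\item If $t_1<\dots<t_m$, the planes $T_i^{t_i}$ can be taken pairwise disjoint.
\item If all $t_i$ lie on the same side of $s$, the $T_i^{t_i}$ generate $\cW(X,\ff_s)$. The functor $\cW(X,\ff_s)\to\cW(X)$ is a localization.
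\item Let $t,t',s$ be distinct. Travel around the circle of pages in the direction of increasing height, starting from $t$. If $s$ is met before $t'$, then
\[CF(T_i^t,T_j^{t'})\to\hom_{\cW(X,\ff_s)}(T_i^t,T_j^{t'})\]
is a quasi-isomorphism.
\item In the situation of {\rm(2)}, the morphism space from $T_i^{t_i}$ to $T_j^{t_j}$ has finite-dimensional cohomology. This cohomology is $0$ for $i>j$ and $k$ for $i=j$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), move the ends while keeping their order. Part (2) is generation by thimbles and stop removal \cite[Corollary 1.17, Theorem 1.20]{GPS2}.

For (3), push $\partial T_i^t$ positively through the pages until it lies just below $\ff_s$. Then follow the contact vector field $(s-t)\partial_t-Z_F$, whose contact Hamiltonian $s-t$ is positive there. This positive isotopy converges to the stop, so it is cofinal \cite[Lemma 3.29]{GPS1}. It never meets $\partial T_j^{t'}$, so its continuation maps are quasi-isomorphisms.

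For (4), note that changing a height without crossing $s$ does not change the isomorphism class of a thimble. The claim then follows from (1), (3) and $HF^*(T_i^{t+1},T_i^t)=H^*(T_i)=k$.
\end{proof}

\section{Proper modules over wrapped Fukaya categories}\label{sec main}

\subsection{Main result}

\begin{thm}\label{thm main}
Let $X$ be a Weinstein manifold of finite type and of dimension $2n\geq4$, and let $E\in\Prop\cW(X)$. Then $E$ is a direct summand of $\cY(L,b)$ for some $(L,b)\in\cF(X)$. Moreover, $L$ is a union of immersed spheres with trivial local systems of rank one.
\end{thm}

\begin{cor}\label{cor equivalence}
The functor $\cY$ induces an equivalence $\Perf\cF(X)\simeq\Prop\cW(X)$. For each proper module $E$, the module $E\oplus E[1]$ is the Yoneda module of a union of immersed spheres with a bounding cochain.
\end{cor}

\begin{proof}
The category $\Prop\cW(X)$ is idempotent complete, so the first claim follows from Theorem \ref{thm main} and \ref{F4}. Write $\cY(L,b)\simeq E\oplus E'$. The endomorphism $0\oplus\mathrm{id}_{E'}$ comes from $\cF(X)$ by \ref{F4}, and its cone is $E\oplus E[1]$. The proof of Lemma \ref{lem cones} realizes this cone on two copies of $L$.
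\end{proof}

We construct $L$ in Section \ref{subsec closing} and $b$ in Section \ref{subsec proof}. We may assume $E\neq0$.

\subsection{Closing up thimbles}\label{subsec closing}

Put $\ff'=\ff_0$.

\begin{lem}\label{lem twisted}
The pull-back of $E$ to $\cW(X,\ff')$ is represented by a twisted complex whose terms are suitably graded thimbles $T_{i(1)},\dots,T_{i(N)}$ at positive heights. We have $i(1)\leq\dots\leq i(N)$, and the differential maps the $p$-th term to the $q$-th only if $i(p)<i(q)$.
\end{lem}

\begin{proof}
We use Lemma \ref{lem lefschetz} (2) and (4). Let $E_1$ be a nonzero proper module over $\cW(X,\ff')$, and let $j$ be the largest index with $H^*E_1(T_j)\neq0$. The cone of the evaluation map $H^*E_1(T_j)\otimes T_j\to E_1$ is proper and is acyclic on $T_i$ for all $i\geq j$. Now use induction on $j$.
\end{proof}

The number $N$ does not depend on $\ell$, so we may take $\ell>12N+m+1$. Put $h_p=11N-p$ for $1\leq p\leq N$, and define
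\[K_p=T_{i(p)}^{h_p},\qquad K_p'=T_{i(p)}^{-h_p},\qquad D_j=T_j^{12N+m-j},\qquad\ff=\ff_{12N+m}.\]
We grade $K_p$ as in Lemma \ref{lem twisted}. In order of increasing height, the ends and stops are
\begin{equation}\label{eqn order}
K_1',\dots,K_N',\quad\ff',\quad K_N,\dots,K_1,\quad D_m,\dots,D_1,\quad\ff.
\end{equation}
We can arrange that
\begin{equation}\label{eqn disjoint}
K_p'\cap K_q'=\varnothing\quad\text{whenever } i(p)\neq i(q).
\end{equation}
To do so, start from disjoint thimbles as in Lemma \ref{lem lefschetz} (1). The copies of different thimbles are then obtained by dragging ends within disjoint ranges of heights. A small compactly supported Hamiltonian perturbation puts all the planes in general position and preserves \eqref{eqn disjoint}.

Choose a Liouville domain $X_0$ such that the planes are cylindrical and pairwise disjoint on $X\setminus\operatorname{int}X_0=\{r\geq r_0\}$, where $\theta=r\alpha$. Let $R$ be large. Let $\gamma_p$ be the arc in the $(r,t)$-plane obtained by slightly rounding the corners of the path
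\[(r_0,-h_p)\to(Rh_p,-h_p)\to(Rh_p,h_p)\to(r_0,h_p).\]
In the symplectization of the slab, set
\[U_p=\{(r,x,\tau+t)\mid (x,\tau)\in\Lambda_{i(p)},\ (r,t)\in\gamma_p\}.\]
Then $\theta|_{U_p}=r\,dt$, so $U_p$ is Lagrangian. It is embedded because $\Lambda_{i(p)}$ embeds in $F$. The arcs are nested, and points with the same $r$ on different arcs have heights differing by at least $1$. Since $|\tau|<\frac14$, the $U_p$ are disjoint from each other and from the $D_j$. The numbers $A_p=\int_{\gamma_p}r\,dt$ are close to $2Rh_p^2$, so
\begin{equation}\label{eqn areas}
0<A_N<\dots<A_1<2A_N.
\end{equation}

Define
\[S_p=(K_p'\cap X_0)\cup U_p\cup(K_p\cap X_0),\qquad L=\bigcup_pS_p.\]
Each $S_p$ is an immersed sphere, and it is null-homotopic because its two discs differ by dragging the end. As $n\geq2$, it is exact and the brane structure of $K_p$ extends over it. We give $K_p'$ the induced brane structure. All double points of $L\cup\bigcup_jD_j$ lie in the interior of $X_0$.

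Next we fix the potential. Let $C>0$ bound the oscillation of the primitives of $\theta$ on the discs $K_p\cap X_0$ and $K_p'\cap X_0$. This bound is independent of $R$. Normalize the potential of $S_p$ to be $3Cp$ on $K_p\cap\partial X_0$. It is then $3Cp-A_p$ on $K_p'\cap\partial X_0$. For large $R$, using \eqref{eqn disjoint}, the generators of $L$ of positive action are exactly those of
\begin{equation}\label{eqn generators}
CF(K_p,K_q)\ \ (p<q),\qquad CF(K_p',K_q)\ \ (\text{all }p,q),\qquad CF(K_p',K_q')\ \ (p<q,\ i(p)=i(q)).
\end{equation}
Give $D_1,\dots,D_m$ very negative potentials, so that they precede $L$ in the sense of \ref{F2}. Choose $J$ as in \ref{F1} for $L\cup\bigcup_jD_j$.

Let $g$ be the smooth function on the domain of this immersion with $g=0$ on $K_p\cap X_0$ and on $D_j$, with $g=-A_p$ on $K_p'\cap X_0$, and with $dg=\theta$ on $U_p$. The {\em weight} of a generator is
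\[w(x)=g(\text{target})-g(\text{source}).\]
The three families in \eqref{eqn generators} have weights $0$, $A_p$ and $A_p-A_q$, respectively.

\begin{lem}\label{lem weights}
Let $u$ be a $J$-holomorphic disc with boundary on $L\cup\bigcup_jD_j$, output $x_0$ and inputs $x_1,\dots,x_d$. Then $w(x_0)\geq\sum_{i\geq1}w(x_i)$. Equality holds if and only if $u$ is contained in $X_0$.
\end{lem}

\begin{proof}
Summing over the boundary arcs gives $\int_{\partial u}dg=w(x_0)-\sum_{i\geq1}w(x_i)$. This vanishes if $u$ lies in $X_0$.

In general, take $\rho>r_0$ generic and close to $r_0$, and let $\Sigma=u^{-1}\{r\geq\rho\}$. The function $g$ is locally constant where $r\leq\rho$, and $dg=\theta$ where $r\geq\rho$. By Stokes' theorem,
\[\int_\Sigma u^*d\theta=\int_{\partial u}dg+\int_{u^{-1}\{r=\rho\}}u^*\theta.\]
The last term is non-positive, as in \cite[Lemma 7.2]{AS10}. Indeed, if $\xi$ is a positively oriented tangent vector to this part of $\partial\Sigma$, then $j\xi$ points into $\Sigma$. Since $J$ is of contact type, $\theta(du(\xi))=-dr(du(j\xi))\leq0$. Hence $\int_{\partial u}dg$ is at least the area of $u|_\Sigma$. If it vanishes, then $u$ lies in $\{r\leq\rho\}$ for all such $\rho$, and so in $X_0$.
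\end{proof}

The same argument with $g=0$ shows that discs with boundary on the non-compact planes $D_j,K_p',K_p$ lie in $X_0$. Thus {\em the weight-preserving operations for $L\cup\bigcup_j D_j$ are the operations for these non-compact planes}.

Let $\fg\subset\fg(L)$ be the sum of the spaces
\[\fg_0=\bigoplus_{i(p)<i(q)}CF(K_p,K_q),\qquad\fg_{A_p}=\bigoplus_qCF(K_p',K_q)\quad(1\leq p\leq N).\]

\begin{lem}\label{lem subalgebra}
The subspace $\fg$ is a curved $A_\infty$-subalgebra of $\fg(L)$.
\end{lem}

\begin{proof}
Suppose that a disc has all its inputs in $\fg$ and an output not in $\fg$. By \eqref{eqn generators}, the output goes from $S_p$ to $S_q$ with $p\neq q$ and $i(p)=i(q)$. By \eqref{eqn areas}, its weight is less than $A_N$. By Lemma \ref{lem weights}, all inputs therefore lie in $\fg_0$. Along the boundary of the disc, the component of $L$ changes only at inputs, and each change strictly increases $i$. So either $i(p)<i(q)$, or there are no inputs and $p=q$. Both cases are contradictions.
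\end{proof}

\subsection{Proof of Theorem \ref{thm main}}\label{subsec proof}

Let $\cO$ be the directed category on
\[D_1,\dots,D_m,\quad\{K_p'\},\quad K_1,\dots,K_N,\]
in this order, with no morphisms between distinct $K_p'$. Let $\cO'\subset\cO$ be the full subcategory on the $D_j$ and the $K_p'$. Let $\cA\subset\cO'$ be the full subcategory on the $D_j$.

By \eqref{eqn order} and Lemma \ref{lem lefschetz}, the functor $\cA\to\cW(X,\ff)$ is cohomologically fully faithful and its image generates. Consequently,
\begin{equation}\label{eqn restriction}
\Mod\cW(X)\to\Mod\cA\quad\text{is fully faithful.}
\end{equation}

Likewise, $CF(K_p,K_q)\to\hom_{\cW(X,\ff')}(K_p,K_q)$ is a quasi-isomorphism for $p<q$. So the twisted complex of Lemma \ref{lem twisted} lifts to $\cO$, one value of $i$ at a time. We obtain
\[\bE=\Big(\bigoplus_pK_p,\ \delta\Big)\in\Tw\cO,\qquad\delta\in\fg_0^1.\]
Write $CF(-,\bE)$ for the module $\hom_{\Tw\cO}(-,\bE)$ over $\cO'$, and $\bE_\cA$ for its restriction to $\cA$.

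The next lemma is where we use that $E$ is a module over $\cW(X)$. This allows us to regard it as a module for either position of the stop.

\begin{lem}\label{lem key}
The module $\bE_\cA$ is quasi-isomorphic to the restriction of $E$ to $\cA$. For every $p$, the Yoneda map
\begin{equation}\label{eqn yoneda}
CF(K_p',\bE)\longrightarrow\hom_\cA\big(CF(-,K_p'),\bE_\cA\big)
\end{equation}
is a quasi-isomorphism.
\end{lem}

\begin{proof}
First use the stop $\ff'$. By \eqref{eqn order}, the end of $K_p'$ reaches $\ff'$ before it reaches the end of any $K_q$. The same holds for $D_j$, whose end travels around the open book. By Lemma \ref{lem lefschetz} (3), the natural map
\[CF(-,\bE)\to\hom_{\cW(X,\ff')}(-,\bE)\]
is therefore a quasi-isomorphism of $\cO'$-modules. By Lemma \ref{lem twisted}, $CF(-,\bE)$ is thus quasi-isomorphic to the pull-back of $E$ along $\cO'\to\cW(X)$. This proves the first claim.

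Now use the stop $\ff$. Put $\mathcal C=\cW(X,\ff)$, and let $E_1$ be the pull-back of $E$ to $\mathcal C$. The functor $\cO'\to\cW(X)$ also factors through $\mathcal C$, so $CF(-,\bE)$ is quasi-isomorphic to the pull-back of $E_1$. Yoneda maps are natural in the module and compatible with pull-back \cite[Sections 1l, 2g]{Sei}. Hence, on cohomology, \eqref{eqn yoneda} is the composite
\[E_1(K_p')\to\hom_{\mathcal C}\big(\mathcal C(-,K_p'),E_1\big)\to\hom_\cA\big(\mathcal C(-,K_p')|_\cA,E_1|_\cA\big)\to\hom_\cA\big(CF(-,K_p'),E_1|_\cA\big).\]
The first map is a quasi-isomorphism by the Yoneda lemma. The second is one because $\cA$ generates $\mathcal C$. The third is one by Lemma \ref{lem lefschetz} (3), since the end of $D_j$ reaches $\ff$ before it reaches the end of $K_p'$.
\end{proof}

Let $M=\bigoplus_jCF(D_j,L)$. Counting discs makes $M$ a bimodule over $\cA$ and the curved algebra $\fg$. It decomposes as $M=M_0\oplus\bigoplus_pM_p$, where
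\[M_0=\bigoplus_{j,q}CF(D_j,K_q)\ \text{ has weight }0,\qquad M_p=\bigoplus_jCF(D_j,K_p')\ \text{ has weight }-A_p.\]
Let $\fn=\hom_\cA(M,\bE_\cA)$ be the space of pre-module homomorphisms. It is a right $\fg$-module by precomposition with the bimodule operations. We have $\fn=\fn_0\oplus\bigoplus_p\fn_{A_p}$, where
\[\fn_0=\hom_\cA(M_0,\bE_\cA),\qquad\fn_{A_p}=\hom_\cA(M_p,\bE_\cA).\]
By Lemma \ref{lem weights}, the operations of $\fg$ and $\fn$ do not decrease weight, and their weight-preserving parts are those of $\cO$. Operations with many inputs vanish by the energy identity in \ref{F1}.

The module $M_0$, twisted by $\delta$ using the weight-preserving operations, is $\bE_\cA$. Let $\phi_0\in\fn_0$ be its identity map. Then $(\delta,\phi_0)$ solves \eqref{eqn MC} for $\bar\mu$.

Consider the map $\Psi_{A_p}$. The discs that contribute to it, and to the differentials of its source and target, lie in $X_0$. Hence no $\delta$ can be inserted along a boundary arc on $K_p'$. It follows that $\Psi_{A_p}$ is, up to sign, the map \eqref{eqn yoneda}. By Lemmas \ref{lem key} and \ref{lem lifting}, there is a solution $(b,\phi)$ of \eqref{eqn MC} with weight zero part $(\delta,\phi_0)$.

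By Lemma \ref{lem subalgebra}, $b$ is a bounding cochain for $L$. Let $M^b$ be the $\cA$-module obtained by inserting $b$. By \ref{F3}, it is the restriction of $\cY(L,b)$. The second equation in \eqref{eqn MC} says that $\phi\colon M^b\to\bE_\cA$ is a module homomorphism.

The highest weight occurring in $M$ is $0$. Hence $M_0$ is a submodule of $M^b$. Its structure maps involve only $\delta$ and weight-preserving discs, so this submodule is $\bE_\cA$. The terms of $\phi$ of positive weight vanish on $M_0$, so $\phi$ restricts to the identity there. Thus $\bE_\cA$ is a retract of $M^b$. By Lemma \ref{lem key} and \eqref{eqn restriction}, $E$ is a retract of $\cY(L,b)$. \qed

\section{The immersed compact Fukaya category of plumbings}\label{sec plumbing}

Let $n\geq3$. Let $P$ be a plumbing of the cotangent bundles of closed connected oriented $n$-manifolds $M_v$ along a finite quiver $Q$, graded by integers $d_e$ as in \cite[Section 2]{JKL1}. The Liouville form vanishes on the cores $M_v$.

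The cocores $L_v$ generate $\cW(P;d_e)$. By \cite[Theorem 6.5]{KL}, their endomorphism category is quasi-equivalent to the dg category freely generated by semifree models of $C_{-*}(\Omega(M_v\setminus\mathrm{pt}))$ and morphisms $x_e,y_e,h_v$. Here
\[|x_e|=d_e,\quad|y_e|=2-n-d_e,\quad|h_v|=1-n,\qquad dx_e=dy_e=0,\]
\[dh_v=\eta_v+\sum_{e=v\to\bullet}\pm y_ex_e+\sum_{e=\bullet\to v}\pm x_ey_e,\]
and $\eta_v$ is a chain of loops of degree $2-n$. This equivalence is obtained by gluing the categories of sectors, one for each vertex and one for each arrow.

\begin{thm}\label{thm plumbing}
Let the $d_e$ be arbitrary and let $E\in\Prop\cW(P;d_e)$. Then $E\simeq\cY(L,b)$ for some $(L,b)\in\cF(P;d_e)$. The Lagrangian $L$ consists of one push-off of $M_v$ for each pair $(v,s)$ with $H^sE(L_v)\neq0$, carrying a local system with stalk $H^sE(L_v)$. Hence $\cF(P;d_e)\simeq\Prop\cW(P;d_e)$.
\end{thm}

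\begin{proof}
\noindent{\em Step 1: A second grading.}
Put $\zeta_e=(2-n)/2-d_e$. These numbers define a $1$-cocycle on $Q$, which we pull back along the map $P\to Q$ collapsing the vertex sectors. The result is trivialized on each sector, on each cocore and on the domain of each core. It therefore assigns a number $\zeta(x)\in\frac12\Z$ to each Floer generator between cocores and push-offs of cores. All operations preserve the total value of $\zeta$, since discs are simply connected.

The equivalence above is glued from sectors, so it respects this grading. With a suitable sign convention, $\zeta(x_e)=\zeta_e=-\zeta(y_e)$, and $\zeta=0$ on the other generating morphisms.

Put $\deg'=\deg+\zeta$. Then $\deg'x_e=\deg'y_e=(2-n)/2<0$ and $\deg'h_v\leq-2$. Let $\cA$ be a bigraded minimal model of the category of cocores. It follows that $\deg'\leq0$ on $\cA$, and that the part with $\deg'=0$ is
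\[\cA_0=\prod_vk[\pi_1(M_v\setminus\mathrm{pt})]=\prod_vk[\pi_1M_v].\]

\medskip
\noindent{\em Step 2: Weights on modules.}
Replace $E$ by a minimal $\cA$-module with underlying space $H=\bigoplus H_v^s$, where $H_v^s=H^sE(L_v)$. For homogeneous $a_1,\dots,a_r\in\cA$, assign to a component $H^s\otimes a_1\otimes\dots\otimes a_r\to H^{s'}$ of a multilinear map the weight
\[s-s'-\sum\zeta(a_i).\]
Weights add under composition and are preserved by the operations of $\cA$.

A structure map of $E$ has $r\geq1$ and $s'=s+\sum\deg a_i+1-r$. Its weight is therefore
\[r-1-\sum\deg'a_i\geq0,\]
with equality only if $r=1$ and $a_1\in\cA_0$. So the structure maps of weight zero define a module $H_0$, which is a direct sum of representations $\rho_{v,s}$ of $\pi_1M_v$ on the spaces $H_v^s$.

\medskip
\noindent{\em Step 3: The Lagrangian.}
The two generators at a plumbing point have opposite values of $\zeta$. Hence we can choose a function $c$ on $\bigsqcup_vM_v$ that is locally constant near the plumbing points and satisfies $c(\text{target})-c(\text{source})=\zeta(x)$ for each generator $x$ at such a point.

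In a Weinstein neighbourhood of the (possibly immersed) core $M_v$, write $\theta=\theta_{\mathrm{can}}+d\beta$, where $\beta=0$ on the zero section. For small $\epsilon>0$ and generic functions $g_{v,s}$, let $M_{v,s}$ be the graph of $d(\epsilon c+\epsilon^2g_{v,s})$. Give it the potential
\[-\epsilon s+\epsilon c+\epsilon^2g_{v,s}+\beta\]
and the local system $\rho_{v,s}$. Grade it so that $CF(L_v,M_{v,s})=H_v^s$ lies in degree $s$. Let $L$ be the union of the $M_{v,s}$ with $H_v^s\neq0$.

To a generator $x$ from $M_{v,s}$ to $M_{v',s'}$, assign the weight $w(x)=s-s'+\zeta(x)$. Then
\[a(x)=\epsilon\,w(x)+O(\epsilon^2).\]
Indeed, at an intersection of two push-offs of the same sheet, the terms $c$ and $\beta$ cancel and $\zeta(x)=0$. Near a plumbing point, both sheets are $O(\epsilon^2)$-close to the cores, and the formula follows from the choice of $c$. So, for small $\epsilon$, every generator of positive weight has positive action.

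The Morse cochains of $L$ have weight zero, and all operations preserve weight. Thus the part $\fg$ of $CF(L,L)$ of positive weight is a subalgebra of $\fg(L)$. Moreover, $L$ has no curvature. The boundary of a disc with a single corner would project to a loop of $Q$, which is not contractible. So $(L,0)\in\cF(P;d_e)$.

\medskip
\noindent{\em Step 4: The bounding cochain.}
The module $\cY(L,0)$ has underlying space $H$, and its structure maps have weight zero. By Step 2, it is determined by the action of $\cA_0$. This action is the holonomy of the local systems, by \cite{Abo12} and \cite[proof of Theorem 4.5]{JKL1}. Hence $\cY(L,0)=H_0$.

By \ref{F4}, the Yoneda map $CF(L,L)\to\hom_\cA(H_0,H_0)$ is a quasi-isomorphism. It preserves weights, so it is a quasi-isomorphism in each weight.

Let $\fn$ be the part of $\hom_\cA(H_0,E)$ of non-negative weight. It is a right $\fg$-module by precomposition, and its operations do not decrease weight, by Step 2. Its weight-preserving differential is that of $\hom_\cA(H_0,H_0)$. Apply Lemma \ref{lem lifting} with $\delta=0$ and $\phi_0=\mathrm{id}_H$. Up to sign, $\Psi_w$ is the weight $w$ part of the Yoneda map, so the hypothesis holds.

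We obtain a bounding cochain $b\in\fg^1$ and a homomorphism $\phi\colon\cY(L,b)\to E$. Since $\phi$ is the identity plus terms of positive weight, it is inverted by a geometric series. The last assertion of the theorem follows from \ref{F4}.
\end{proof}

\begin{exa}
The single-degree modules used in \cite{JKL1} do not suffice for general gradings. Let $Q$ have one vertex, with core $S^n$, and two loops of degrees $d_1=1$ and $d_2=-1$. Let $E=k\oplus k[-1]$ with zero differential. Let $x_1$ and $x_2$ map the two summands isomorphically to each other, and let $y_1,y_2,h$ act by zero.

The element $x_1x_2$ is not nilpotent on $H^*E$. It acts by zero on the cohomology of any module concentrated in one degree, and nilpotence is preserved by cones and summands. So such modules do not split-generate $E$. Theorem \ref{thm plumbing} realizes $E$ on two push-offs of the immersed core.
\end{exa}

\section{Applications and examples}\label{sec applications}

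\subsection{Microlocal sheaves and Grothendieck groups}

Suppose that $X$ is stably polarized and carries the induced grading and orientation data. Then \cite{Nad16,GPS3} identify $\Prop\cW(X)$ with the category $\mu\mathrm{Sh}(\mathbb L)$ of microlocal sheaves with perfect microstalks on a subanalytic skeleton $\mathbb L$. We use the conventions of \cite[Section 4.2]{JKL1}.

\begin{cor}
Let $X$ be a Weinstein manifold of finite type and of dimension at least four.
\begin{enumerate}
\item If $X$ is stably polarized, then $\Perf\cF(X)\simeq\mu\mathrm{Sh}(\mathbb L)$.
\item A proper module is the Yoneda module of an object of $\cF(X)$ if and only if its class lies in the image of $K_0(\cF(X))\to K_0(\Prop\cW(X))$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) follows from Corollary \ref{cor equivalence}. By that corollary and Lemma \ref{lem cones}, $\cF(X)$ is a dense triangulated subcategory of $\Prop\cW(X)$. Membership in a dense triangulated subcategory is detected in $K_0$ \cite[Theorem 2.1]{Tho}, which gives (2).
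\end{proof}

\subsection{A proper module that is not a compact Lagrangian}

\begin{thm}\label{thm example}
For every field $k$ and every sufficiently large $n$, there are a Weinstein manifold $X$ of dimension $2n$ with $c_1(X)=0$ and a module $E\in\Prop\cW(X)$ that is not quasi-isomorphic to any twisted complex of objects of $\cF(X)$.
\end{thm}

Let $k_0$ be the prime field of $k$. Choose an odd prime $p$ greater than the characteristic. Then $p$ is invertible in $k_0$, and $k_0^\times$ has no element of order $p$. Put $G=(\Z/p)^2$, and consider the $G$-sets
\[S_-=G\sqcup\{p\text{ fixed points}\},\qquad S_+=\bigsqcup_{|H|=p}G/H.\]
Every nontrivial character of $G$ is trivial on exactly one of the $p+1$ subgroups $H$ of order $p$. Therefore
\begin{equation}\label{eqn brauer}
k_0[S_-]\cong k_0[S_+]\quad\text{as representations of }G.
\end{equation}
The following lemma lets oriented bordism distinguish the two $G$-sets.

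\begin{lem}\label{lem euler}
There are a ring spectrum $h$ with a ring map $MSO\to h$, a finite complex $Z$ with $\pi_1Z=G$, and a class $e\in h^0(Z)$ with the following properties. The class $e$ vanishes on every nontrivial connected cover of $Z$, and $je\neq0$ for $1\leq j\leq p$.
\end{lem}

\begin{proof}
Let $h$ be Morava $E$-theory of height two at $p$. It is complex oriented and $2$ is invertible in it. So it receives a ring map from $MSO$, through $MSO[\frac12]\simeq MSp[\frac12]\to MU[\frac12]$. By \cite[Section 5]{HKR},
\[h^0(BG)=h^0[[x,y]]/([p](x),[p](y))\]
is a free module over $h^0=W(\mathbb F_{p^2})[[u_1]]$. Its reduction modulo the maximal ideal of $h^0$ is $\mathbb F_{p^2}[x,y]/(x^{p^2},y^{p^2})$.

Writing $+_F$ for the formal group law, let
\[e=y\prod_{i=0}^{p-1}\big(x+_F[i](y)\big).\]
This is the product of the Euler classes of $p+1$ characters whose kernels are the subgroups of order $p$. So $e$ restricts to zero on every proper subgroup. The lowest-order term of its reduction is $x^py-xy^p\neq0$. Thus $e\neq0$, and $e$ has infinite order by freeness.

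The $h$-cohomology groups of finite complexes are profinite, so $h^0(BG)$ is the inverse limit over the finite skeleta of $BG$. Take $Z$ to be a sufficiently large skeleton.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm example}]
\noindent{\em Step 1: The manifold.}
Let $n\geq2\dim Z+3$. Let $\Theta\subset\R^n$ be a smooth regular neighbourhood of $Z$, and put $B=\partial\Theta$. By general position, $\pi_1B=G$, and the map $B\to\Theta\simeq Z$ has a homotopy section $\sigma\colon Z\to B$.

Let $\pi_\pm\colon B_\pm\to B$ be the covers with fibres $S_\pm$. Give $B$ a real analytic structure, and choose generic analytic functions $f_-\colon B_-\to(0,\frac12)$ and $f_+\colon B_+\to(\frac12,1)$. Put $Y=B\times\R/\Z$. By a dimension count, the upward conormals to the graphs of $f_\pm$ form an embedded Legendrian
\[\Lambda\cong B_-\sqcup B_+\subset\partial_\infty T^*Y.\]
Denote its components by $\Lambda_j$ and their covering maps by $\pi_j\colon\Lambda_j\to B$. Let $I$ be the set of the $p$ indices for which $\Lambda_j=B$.

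We choose a filling $W_j$ of each $\Lambda_j$. For $j\notin I$, let $W_j$ be the corresponding cover of $\Theta$. For $j\in I$, let $W_j=S^n\setminus\operatorname{int}\Theta$. This manifold is $(n-\dim Z-2)$-connected, so
\begin{equation}\label{eqn null}
Z\xrightarrow{\ \sigma\ }B\hookrightarrow W_j\quad\text{is null-homotopic for }j\in I.
\end{equation}

Put $W=\bigsqcup_jW_j$. Let $X$ be the Weinstein manifold obtained by gluing the sector $T^*W$ to the sector $(T^*Y,\Lambda)$ along $T^*\Lambda$. It is homotopy equivalent to the double mapping cylinder of $Y\leftarrow\Lambda\to W$. The manifolds $Y$ and $W$ are stably parallelizable, and we use background class zero. Since $H^1(\Lambda;\Z)=0$, the standard complex volume forms on the two pieces glue. Thus $c_1(X)=0$, and for the resulting grading structure every graded Lagrangian is oriented.

\medskip
\noindent{\em Step 2: The module.}
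We work over $k_0$ and extend scalars at the end. On $B\times\R$, consider the sheaves $\cG_\pm=(\pi_\pm\times\mathrm{id})_*(k_0)_{\{t\geq f_\pm\}}$. Restriction to closed subsets and \eqref{eqn brauer} give a morphism
\[\cG_-\to\pi_{-*}k_0\boxtimes(k_0)_{[1/2,\infty)}\cong\pi_{+*}k_0\boxtimes(k_0)_{[1/2,\infty)}\to\cG_+.\]
Its cone $\cG$ is supported in $B\times(0,1)$, so we may regard it as a complex of sheaves on $Y$. It has finite-dimensional stalks, microsupport at infinity $\Lambda$, and one-dimensional microstalks.

By \cite[Theorem 1.1]{GPS3}, $\Perf\cW(T^*Y,\Lambda)^{\mathrm{op}}$ is equivalent to the category of compact objects among sheaves with microsupport at infinity in $\Lambda$. Under this equivalence, cotangent fibres corepresent stalks and linking discs corepresent microstalks. Taking linear duals if necessary, $\cG$ therefore gives a proper module $E_1$ over $\cW(T^*Y,\Lambda)$ whose value on each linking disc is one-dimensional.

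The pull-back of $E_1$ to $\cW(T^*\Lambda_j)\simeq\Tw C_{-*}(\Omega\Lambda_j)$ is a module of rank one. Up to shift, such a module is determined by a character $\pi_1\Lambda_j\to k_0^\times$. This character is trivial because $\pi_1\Lambda_j$ is a $p$-group. So the module is the pull-back of a shift of the trivial rank one module over $\cW(T^*W_j)\simeq\Tw C_{-*}(\Omega W_j)$.

By the gluing theorem \cite[Theorem 1.28]{GPS2}, $\cW(X)$ is, up to taking twisted complexes, the homotopy pushout of
\[\cW(T^*Y,\Lambda)\leftarrow\cW(T^*\Lambda)\to\cW(T^*W).\]
Hence our modules glue to a proper module $E$ over $\cW(X)$. Its value on a cotangent fibre $C_j$ of $W_j$ is one-dimensional.

\medskip
\noindent{\em Step 3: The obstruction.}
Suppose that $E$ is a twisted complex of objects of $\cF(X)$. By Lemma \ref{lem cones}, $E\simeq\cY(L,b)$ for some $(L,b)$. Let $L'$ contain as many copies of each component of the domain of $L$ as the rank of its local system. Then $L'\to X$ is a map from a closed oriented $n$-manifold. Its intersection number with $C_j$ is, up to sign, the Euler characteristic of $CF(C_j,L)$. So it equals $\epsilon_j=\pm1$.

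Make the map from $L'$ to the double mapping cylinder transverse to $\Lambda$, and cut along the preimage. We obtain maps $(L_j',\partial L_j')\to(W_j,\Lambda_j)$ of degree $\epsilon_j$, and a remaining piece that maps to $Y$. Composing with $Y\to B$, the remaining piece shows that
\[\sum_j\pi_{j*}[\partial L_j']=0\quad\text{in }MSO_{n-1}(B).\]

Map this identity to $h$-homology and cap it with the pull-back of $e$ to $B$. For $j\notin I$ we have $\pi_j^*e=0$, so these terms vanish by the projection formula. For $j\in I$, Poincar\'e--Lefschetz duality gives $[L_j',\partial L_j']=u_j\cap[W_j,\partial W_j]$, where $u_j\in MSO^0(W_j)$ restricts to $\epsilon_j$ at a point. Thus $[\partial L_j']=u_j|_B\cap[B]$, and Poincar\'e duality on $B$ gives
\[e\cdot\sum_{j\in I}u_j|_B=0\quad\text{in }h^0(B).\]

Pull back along $\sigma$. By \eqref{eqn null}, $u_j$ becomes the integer $\epsilon_j$, so $(\sum_{j\in I}\epsilon_j)\,e=0$ in $h^0(Z)$. But a sum of $p$ signs is odd, hence nonzero, and has absolute value at most $p$. This contradicts Lemma \ref{lem euler}.
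\end{proof}

\end{document}
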